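\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\LL}{\mathbb L}
\newcommand{\hc}{\mathrm{h.c.}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[N\'eel order in a Kondo lattice model]{N\'eel order in the weakly coupled
Kondo lattice model on the honeycomb lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
We consider the half-filled Kondo lattice model on the honeycomb lattice. The electrons
have the ordinary nearest-neighbor hopping, without magnetic flux. The localized spins
have any magnitude $S\ge1/2$ and do not interact directly. For all sufficiently small
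Kondo couplings $J\ne0$, we obtain three results.
(i) The $\mathrm{SU}(2)$ symmetry is spontaneously broken at zero temperature, and the
staggered magnetization of the localized spins is bounded below uniformly in $J$.
(ii) The electrons carry a staggered moment of exact order $|J|$.
(iii) As $J\to0$, the localized spins approach a ground state of the RKKY Hamiltonian,
and every translation-invariant ground state of that Hamiltonian has N\'eel order.
This establishes the magnetic side of Doniach's phase diagram for this lattice,
including the case $S=1/2$.

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

In the Kondo lattice model, conduction electrons are coupled by an exchange $J$ to one
localized spin at each site~\cite{TSU}. The spins feel each other only through the
electrons. At second order in $J$ this produces the Ruderman--Kittel--Kasuya--Yosida
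(RKKY) interaction~\cite{RK}. Doniach~\cite{Doniach} argued that this interaction orders
the spins when $J$ is small, while at large $J$ each spin forms a singlet with an
electron. Monte Carlo simulations at half filling support this picture on the square and
honeycomb lattices~\cite{Assaad,RDA}. The singlet phase is accessible to convergent
perturbation theory. The ordered phase is not, because at $J=0$ the spins are completely
degenerate and the electrons are gapless. The aim of this paper is to prove that the
ordered phase exists on the honeycomb lattice.

Let us recall what is known rigorously. At half filling, reflection positivity in spin
space determines the total spin of the finite-volume ground state and the signs of its
correlations~\cite{YS,Shen,Tsunetsugu}. This gives long-range order when the two
sublattices differ macroscopically in size, but not when they are equal. Kennedy and
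Lieb~\cite{KL} proved long-range order for electrons coupled to static Ising variables,
where the broken symmetry is discrete. We know of no earlier proof of N\'eel order in the
$\mathrm{SU}(2)$ symmetric Kondo lattice model on a lattice with equal sublattices.

We take our strategy from Goto and Koma~\cite{GK}, who proved flavor symmetry breaking
in a lattice Nambu--Jona-Lasinio model. They derive Gaussian domination from fermionic
reflection positivity~\cite{Lieb,MN}, deduce an infrared bound~\cite{DLS}, and combine it
with the sum rule of Kennedy, Lieb and Shastry~\cite{KLS}. In~\cite{GK} and in the related
works~\cite{GK2,Koma}, the infrared bound comes from a strong nearest-neighbor exchange
or pair-hopping term, and the hopping is a small perturbation with flux $\pi$.
The Kondo lattice raises three new difficulties.

First, the Hamiltonian has no exchange term between different sites, so Gaussian
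domination has to come from the hopping. We attach an auxiliary gapped fermion to each
site and vary the strength of its coupling. A part of such a fermion can be assigned to
the opposite side of a reflection line. This yields Gaussian domination at a cost
quadratic in the strength, and the estimate survives when the auxiliary fermions are
removed.

Second, the resulting infrared bound has a poor constant, so we use it only at very long
wavelengths. At other wavelengths we pass to the limit $J\to0$ and use a sharp infrared
bound for the RKKY Hamiltonian.

Third, we must prove order in that Hamiltonian for $S=1/2$ in two dimensions. For the
nearest-neighbor antiferromagnet on the honeycomb lattice, the classical argument needs
$S\ge3/2$~\cite{AKLT}. On the square lattice, $S=1/2$ was reached only recently, by a
bootstrap computation~\cite{Chadha}. Here the $|x|^{-3}$ tail of the RKKY
interaction~\cite{Saremi} helps, and the necessary estimates can be checked by hand.

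The model is defined in Sec.~\ref{sec:model} and its symmetries are described in
Sec.~\ref{sec:PH}. The theorems are stated in Sec.~\ref{sec:results}. Gaussian domination
is proved in Sec.~\ref{sec:RP}. We treat the RKKY Hamiltonian in Sec.~\ref{sec:RKKY}, the
limit $J\to0$ in Sec.~\ref{sec:weak}, and the Kondo lattice at $J\neq0$ in
Sec.~\ref{sec:LRO}. Appendix~\ref{app} contains the estimates of the RKKY kernel.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hamiltonian of the Kondo lattice model}
\label{sec:model}

Let $\LL$ be the honeycomb lattice and $T$ its adjacency matrix. We put
$\varepsilon_x=1$ on the sublattice $\mathsf A$ and $\varepsilon_x=-1$ on the sublattice
$\mathsf B$. Translations are those of the Bravais lattice. For a translation-invariant
kernel $X$ on $\LL$, $\tau(X)$ denotes the average of $X_{yy}$ over the two sites of a
unit cell.

Each site carries fermions $c_{x\alpha}$, $\alpha=\pm1$, and a spin $S_x$ of magnitude
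$S$. With the Pauli matrices $\sigma^a$, let $s_x^a=\frac12c_x^\dagger\sigma^ac_x$.
The Hamiltonian is
\begin{equation}
H=H_0+JV,\qquad H_0=-\sum_{x,y,\alpha}T_{xy}c^\dagger_{x\alpha}c_{y\alpha},\qquad
V=\sum_xS_x\cdot s_x .
\end{equation}
We write $M_x=\varepsilon_xS_x$ and $M^3[g]=\sum_xg_xM_x^3$. The RKKY Hamiltonian is
\begin{equation}\label{eq:W}
W=-\frac14\sum_{x,y}\chi_{xy}\,M_x\cdot M_y,\qquad
\chi_{xy}=\int_{\mathbb R}\frac{du}{2\pi}\,\bigl|(T-iu)^{-1}_{xy}\bigr|^2 .
\end{equation}
The spectrum of $T$ consists of two Dirac cones near zero, so that
\begin{equation}\label{eq:dos}
\|1_{|T|\le\eta}\,\delta_y\|\le C\eta,\qquad \|e^{-t|T|}\delta_y\|\le C/(1+t).
\end{equation}
Hence $\chi_*:=\sum_y\chi_{xy}$ is finite. Constants $C$ depend only on $S$, unless
indicated otherwise.

For a translation-invariant state $\omega$, the symbols $\omega(H)$, $\omega(V)$ and
$\omega(W)$ denote expectations per site. By a \emph{ground state} we mean an even,
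translation-invariant state that minimizes the energy per site and satisfies
$\omega(X^\dagger[H,X])\ge0$ for all local $X$. Limit points of the zero-temperature Gibbs
states on tori are ground states. Ground states are stationary, and almost every ergodic
component of a ground state is again a ground state~\cite{BR}. With $\Omega$ the GNS
vector, the defining inequality gives, for $a>0$,
\begin{equation}\label{eq:pull}
[H,X]=-aX+Y\quad\Longrightarrow\quad a\|X\Omega\|\le\|Y\Omega\| .
\end{equation}
The same implication holds for ground state vectors in finite volume.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Particle-hole symmetry}
\label{sec:PH}

The transformation $c_{x\alpha}\mapsto\alpha\varepsilon_xc^\dagger_{x,-\alpha}$ preserves
$H$ and $s_x$, and it sends the electron number $n_x$ to $2-n_x$. Averaging a ground state
with its image therefore gives a ground state with $\omega(n_x)=1$ and the same spin
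expectations.

We also need an antilinear version. Fix one of the three bond directions. The
perpendicular bisectors of the bonds in this direction will be called \emph{mirrors}.
They cut no other bonds, and they divide $\LL$ into zigzag chains. The reflection
$\theta$ in a mirror exchanges $\mathsf A$ and $\mathsf B$. Define an antilinear
$*$-isomorphism by
\begin{equation}\label{eq:Theta}
\Theta(c_{x\alpha})=\varepsilon_xc^\dagger_{\theta x,\alpha},\qquad
\Theta(S_x)=-S_{\theta x}.
\end{equation}
Then $\Theta(s_x)=-s_{\theta x}$ and $\Theta(M_x)=M_{\theta x}$, and $\Theta$ maps the part
of $H$ on one side of the mirror to the part on the other side. We put
$\hat c_{x\alpha}=c_{x\alpha}$ for $x\in\mathsf A$ and
$\hat c_{x\alpha}=c^\dagger_{x\alpha}$ for $x\in\mathsf B$, so that
$\Theta(\hat c_{x\alpha})=\varepsilon_x\hat c_{\theta x,\alpha}$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main results}
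\label{sec:results}

Let $m(\omega)$ and $m_{\rm c}(\omega)$ be the averages of $\varepsilon_x\omega(S_x^3)$
and of $\varepsilon_x\omega(s_x^3)$ over a unit cell.

\begin{theorem}\label{th:main}
For every $S\ge1/2$ there are $J_0>0$ and $m_0>0$ with the following property.
If $0<|J|\le J_0$, then $H$ has a ground state $\omega$ with $\omega(n_x)=1$ and
\[
m(\omega)\ge m_0,\qquad m_0\le-\frac{m_{\rm c}(\omega)}{J}\le\frac1{m_0}.
\]
Moreover, for every $b>0$, every ground state $\omega_b$ of $H-b\sum_xM_x^3$ satisfies
$m(\omega_b)\ge m_0$.
\end{theorem}

The last statement says that the spontaneous staggered magnetization, defined as usual
by letting $b\searrow0$ after the infinite-volume limit~\cite{KT}, is positive.

The second theorem identifies the mechanism of the order. Define
\[
m_{\rm LRO}^2(\omega)=\lim_{\Lambda\nearrow\LL}|\Lambda|^{-2}\sum_{x,y\in\Lambda}
\omega(M_x\cdot M_y),
\]
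where the limit is taken along rhombi made of unit cells.

\begin{theorem}\label{th:RKKY}
{\rm(a)} Every limit point, as $J\to0$ with $J\ne0$, of ground states of $H$ restricted
to the localized spins minimizes the energy per site of $W$.

{\rm(b)} Every translation-invariant state that minimizes the energy per site of $W$
satisfies $m_{\rm LRO}^2\ge S(S+1)/100$.
\end{theorem}

\begin{remark}
For $S=1/2$ and large $J>0$, $H$ is a small perturbation of a gapped system of on-site
singlets, to which the theory of~\cite{DFF} applies. There is then no spontaneous
magnetization, so Theorem~\ref{th:main} implies a quantum phase transition in $J$.
\end{remark}

\begin{remark}
The proof gives no explicit value of $J_0$, and it does not show that every ground state
of $H$ is ordered. It does not cover the square lattice without flux, whose hopping is
not reflection positive.
\end{remark}

From now on we take $J>0$. For $J<0$ one replaces $V$ by $-V$, which changes only the
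sign of the response of the electrons.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reflection positivity and Gaussian domination}
\label{sec:RP}

We introduce two families of Hamiltonians, depending on a function
$h:\LL\to[-1/12,1/12]$. For the first, put $Z=\chi_*-\chi_{xx}$, and let
$K_{xy}=\chi_{xy}/Z$ for $x\ne y$ and $K_{xx}=0$. Then $K$ is a symmetric stochastic
kernel. Define
\begin{equation}\label{eq:fam1}
W(h)=-\frac12\sum_{x,y}K_{xy}M_x\cdot M_y-M^3[(1-K)h]+\frac12\av{h,(1-K)h}.
\end{equation}
Up to an additive constant, $W(0)=2W/Z$.

For the second, add auxiliary fermions $p_{x\alpha}$. With $L=3-T$, $\Delta\ge6$ and
$0<\lambda\le1$, define
\begin{align}\label{eq:fam2}
H_\lambda(h)={}&H+\sum_{x,\alpha}\Bigl[\Delta\,p^\dagger_{x\alpha}p_{x\alpha}
+\sqrt{1+\alpha(Lh)_x}\;O_{x\alpha}\Bigr]+2\lambda^4\av{h,Lh},\\
O_{x\alpha}={}&\lambda\,(p^\dagger_{x\alpha}\hat c_{x\alpha}+\hc).\notag
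\end{align}
We extend \eqref{eq:Theta} by $\Theta(p_{x\alpha})=\varepsilon_xp_{\theta x,\alpha}$.

For periodic $h$, let $\mathcal E(h)$ be the ground state energy per site of either
family in the infinite-volume limit. The interactions are summable, so it does not depend
on the boundary conditions.

\begin{proposition}[Gaussian domination]\label{prop:GD}
For both families, $\mathcal E(h)\ge\mathcal E(0)$ for all periodic $h$.
\end{proposition}

We use the following inequality from~\cite{KLS,MN}. Let $X\mapsto\bar X$ be conjugation
by an antiunitary map between two finite-dimensional Hilbert spaces. Let $A$ and $B$ be
Hermitian, and let the list of pairs $(C_i,D_i)$ be closed under taking adjoints. The
lowest eigenvalue $E(A,C;B,D)$ of $A\otimes1+1\otimes\bar B-\sum_iC_i\otimes\bar D_i$
satisfies
\begin{equation}\label{eq:KLS}
2E(A,C;B,D)\ge E(A,C;A,C)+E(B,D;B,D).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:GD}]
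Fix a bond direction. Take a rectangular torus compatible with the periods of $h$, with
one side parallel to the mirrors and an even number of chains. Two opposite mirrors split
it into halves $\Lambda_{\rm L}$ and $\Lambda_{\rm R}$. Let $h^{\rm L}$ and $h^{\rm R}$ be
the reflection-symmetric functions that agree with $h$ on the respective half. We first
show that the ground state energy on the torus obeys
\begin{equation}\label{eq:refl}
2E(h)\ge E(h^{\rm L})+E(h^{\rm R}).
\end{equation}

\emph{Step 1: the family $W(h)$.} On the torus we periodize $K$. By
Lemma~\ref{lem:kernel}(a), $K(x,\theta y)$ is a positive semidefinite kernel on each side
of a mirror of the plane. The periodized kernel $K(x,\theta y)$ is then positive
semidefinite on $\Lambda_{\rm L}$. Indeed, summing over periods parallel to the mirrors
preserves this property, and each perpendicular period replaces $\theta$ by the
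reflection in another mirror that has $\Lambda_{\rm L}$ on one side. Up to a constant,
\[
W(h)=-\frac12\sum_{x,y}K_{xy}\,(M_x-h_xe_3)\cdot(M_y-h_ye_3)
+\frac12\sum_x\bigl[(M^3_x-h_x)^2-(M_x^3)^2\bigr].
\]
After diagonalizing the kernel across the mirrors, \eqref{eq:KLS} gives \eqref{eq:refl}.

\emph{Step 2: the family $H_\lambda(h)$.} On the torus we reverse the sign of the hopping
across one mirror. A gauge transformation moves this sign to any other mirror. The sites
of $\Lambda_{\rm L}$ next to one of the two chosen mirrors lie in $\mathsf A$, and those
next to the other lie in $\mathsf B$. So we may assume that the hopping on a cut bond
$(x,y)$, $x\in\Lambda_{\rm L}$, is
$-\varepsilon_x\sum_\alpha(c^\dagger_{x\alpha}c_{y\alpha}+\hc)$. Note that
$\varepsilon_xc_{y\alpha}=\Theta(c^\dagger_{x\alpha})$.

Call the square of the coupling of an auxiliary mode its \emph{strength}. Two modes of
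energy $\Delta$ attached to the same $\hat c_{x\alpha}$ are unitarily equivalent to one
mode with the sum of their strengths and one free mode. Free modes do not affect the
ground state energy, and we add them whenever needed to make the two halves isomorphic.

For a cut bond $(x,y)$ and a spin $\alpha$, put $\delta=\lambda^2\alpha(h_x-h_y)$.
In $H_\lambda(h)$, the strength at $(x,\alpha)$ exceeds its value in
$H_\lambda(h^{\rm L})$ by $\delta$. The strength at $(y,\alpha)$ falls short of its value
in $H_\lambda(h^{\rm R})$ by $\delta$. If $\delta>0$, we split off from $(x,\alpha)$ a mode
$p'$ of strength $\delta$ and \emph{count it as belonging to the right half}. The term
joining the halves is then
\[
-(a^\dagger b+b^\dagger a),\qquad a=c_{x\alpha},\qquad
b=\varepsilon_xc_{y\alpha}\pm\sqrt\delta\,p'^{\#},
\]
where $p'^{\#}=p'$ for $x\in\mathsf A$ and $p'^{\#}=p'^\dagger$ for $x\in\mathsf B$.
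If $\delta<0$, we do the same with the two sides exchanged.

Let $N$ be the number of fermions in the left half, where modes attached to $\mathsf B$
sites are counted as holes. The left Hamiltonian conserves $N$, and each $a$ lowers it by
one. As in~\cite{Lieb,MN}, represent the odd operators of the right half as
$(-1)^N\otimes b$ and conjugate by $(-1)^{N(N-1)/2}$. This turns $a^\dagger b$ into
$a^\dagger\otimes b$ and leaves the two halves unchanged. Thus \eqref{eq:KLS} applies,
with the bar given by $\Theta$.

We identify the two doubled Hamiltonians near a bond with $\delta>0$. The doubled left
half has the strengths of $H_\lambda(h^{\rm L})$. The doubled right half contains $p'$,
attached to $x$, and its mirror image $p''$, attached to $y$. These restore the strengths
to those of $H_\lambda(h^{\rm R})$. The only extra term is $\pm\delta(p''p'+\hc)$.
In a ground state $\Psi$ of the doubled Hamiltonian, \eqref{eq:pull} gives
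\[
\|p'\Psi\|,\ \|p''\Psi\|\le\frac{2\sqrt\delta}{\Delta},\qquad
2\Delta\|p''p'\Psi\|\le\sqrt\delta\,\bigl(\|p'\Psi\|+\|p''\Psi\|\bigr)+2\delta .
\]
So $\|p''p'\Psi\|\le\delta$, and the extra term has expectation at least $-2\delta^2$.
Without the last term of \eqref{eq:fam2}, inequality \eqref{eq:refl} therefore holds up to
the error $4\lambda^4\sum_{\rm cut}(h_x-h_y)^2$. That term compensates the error exactly,
because
\[
2\av{h,Lh}=\av{h^{\rm L},Lh^{\rm L}}+\av{h^{\rm R},Lh^{\rm R}}
+2\sum_{\rm cut}(h_x-h_y)^2 .
\]

\emph{Step 3: the three directions.} Let $h^{(j)}$ be obtained by reflecting the
restriction of $h$ to the $j$th chain repeatedly through the torus. The chessboard
argument~\cite{FILS} shows that $E(h)$ is at least the average of the $E(h^{(j)})$.
To recall it, minimize the difference of these two quantities over all functions assembled
from reflected copies of the given chains. By \eqref{eq:refl}, the reflections of a
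minimizer are minimizers. Hence some minimizer uses only one chain, and the minimum is
zero. In the infinite-volume limit we obtain
\begin{equation}\label{eq:chess}
\mathcal E(h)\ge\operatorname{average}_j\mathcal E(h^{(j)}),
\end{equation}
where the $h^{(j)}$ are again periodic.

No torus is suited to all three directions, but \eqref{eq:chess} holds for each of them
and can be iterated; compare~\cite{FL}. Let $D(h)$ be the value of $\av{h,Lh}$ per site,
and choose a direction that contributes at least $D(h)/3$. The average of $D(h^{(j)})$ is
then at most $\frac23D(h)$. After $n$ iterations, $\mathcal E(h)$ is bounded below by an
average of energies $\mathcal E(h')$, in which the average of $D(h')$ is at most
$(2/3)^nD(h)$. Finally, a norm estimate gives
$\mathcal E(h')\ge\mathcal E(0)-\eta(D(h'))$ with $\eta$ bounded and $\eta(0+)=0$.
For the first family one can take
$\eta(D)=C\sum_yK_{xy}\min\{1,|x-y|\sqrt D\}$, and for the second $\eta(D)=C\sqrt D$.
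Letting $n\to\infty$ completes the proof.
\end{proof}

Next we turn Proposition~\ref{prop:GD} into a local inequality. Let $\mathbf H(h)$ be
either family, and let $\omega$ minimize the energy per site of $\mathbf H(0)$. Put
\[
\mathcal C(B)=\tfrac12\,\omega\bigl([B,[\mathbf H(0),B]]\bigr).
\]

\begin{lemma}\label{lem:local}
Let $h$ be real with finite support, and write
$\mathbf H(th)=\mathbf H(0)+t\mathbf H_1+t^2\mathbf H_2+O(t^3)$. For every even, local,
Hermitian $B$,
\begin{equation}\label{eq:local}
\mathcal C(B)+\omega(B\mathbf H_1+\mathbf H_1B)+\omega(\mathbf H_2)\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda$ be a large rhombus and $h'$ an admissible function supported in it.
Repeating $h'$ periodically and using a product trial state, we see from
Proposition~\ref{prop:GD} that
\begin{equation}\label{eq:box}
\mathbf H_\Lambda(h')\ge|\Lambda|\,\mathcal E(0)-o(|\Lambda|),
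\end{equation}
uniformly in $h'$. For small $t$, let $A_\pm=(\cos tB\pm\sin tB)/\sqrt2$, so that
$A_+^2+A_-^2=1$. Place translates of $B$ and $h$ on a grid of spacing $R$ in $\Lambda$.
Starting from $\omega$, perform the measurement $\{A_+,A_-\}$ at each grid point. Given
the outcomes, let $h'$ equal $\pm th$ near each grid point, with the sign of the outcome
there. Apply \eqref{eq:box} to the state after the measurements and average over the
outcomes. Divide by the number of grid points, and let first $\Lambda\nearrow\LL$ and then
$R\to\infty$. The interaction between different grid points disappears, and we obtain
\[
\omega\Bigl(\sum_\pm A_\pm\mathbf H(\pm th)A_\pm-\mathbf H(0)\Bigr)\ge0 .
\]
The left side is $t^2$ times the left side of \eqref{eq:local}, plus $O(t^3)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Long-range order for the RKKY Hamiltonian}
\label{sec:RKKY}

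In this section we prove Theorem~\ref{th:RKKY}(b). Let $\kappa_-(k)\le\kappa_+(k)$ be the
eigenvalues of the $2\times2$ Fourier transform $\hat K(k)$. We write $\int$ for the
normalized average over $k$ and over the two eigenvalues $\kappa$. The following lemma is
proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:kernel}
{\rm(a)} For $x,y$ on the same side of a mirror, $\chi_{x,\theta y}$ is a positive
semidefinite kernel.

{\rm(b)} $\int\kappa=0$ and $\int\kappa^2\le0.13$.

{\rm(c)} $\int r(\kappa)\le0.071$, where
$r(\kappa)=1.32\sqrt2\,\bigl((1-\kappa)^{-1/2}-2\bigr)_+$.
\end{lemma}

Let $\omega$ be a minimizer. Averaging over spin rotations and over the lattice inversion
does not change $m_{\rm LRO}$, so we assume both symmetries. Put
\[
G_{xy}=\omega(M_x\cdot M_y),\qquad e=\sum_yK_{xy}G_{xy},\qquad
F_{xy}=e\,\delta_{xy}-\varepsilon_x\varepsilon_yK_{xy}G_{xy}.
\]

We first note that $K_{xy}G_{xy}\ge0$, by Marshall's sign rule~\cite{Marshall}. After a
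rotation of the $\mathsf B$ spins by $\pi$ about the third axis, $W(0)$ has nonpositive
off-diagonal elements in the $S^3$ basis. By the Perron--Frobenius theorem, deleting the
transverse couplings of one translation class of pairs $\{x,y\}$ cannot lower the ground
state energy. In the state $\omega$, the deletion changes the energy per pair by
$\frac23K_{xy}G_{xy}$, which must therefore be nonnegative. It follows that
\begin{equation}\label{eq:F}
0\le F\le2e,\qquad\tau(F)=e .
\end{equation}

A direct computation gives $\mathcal C(M^3[g])=\frac13\av{g,Fg}$. We apply
Lemma~\ref{lem:local} with $B=\mu M^3[g]$ and optimize over $\mu\in\mathbb R$. This gives
the infrared bound
\begin{equation}\label{eq:IR0}
|\av{g,G(1-K)h}|^2\le\tfrac32\av{g,Fg}\av{h,(1-K)h}.
\end{equation}
It extends to complex $g,h$ by separating real and imaginary parts, and then to all $g,h$
with continuous Fourier transforms.

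The Fourier transform of $G$ is a positive matrix-valued measure. The matrix
$1-\hat K(k)$ is invertible for $k\ne0$, and its kernel at $k=0$ is spanned by $(1,1)$.
By \eqref{eq:IR0}, the measure thus consists of a density $\hat G(k)$ and an atom at $k=0$
in the direction $(1,1)$. The weight of the atom is $m_{\rm LRO}^2$. For a unit eigenvector
$v$ of $\hat K(k)$ with eigenvalue $\kappa$, put $\mathsf g=\av{v,\hat Gv}$ and
$ew^2=\av{v,\hat Fv}$ with $w\ge0$. (If $e=0$, take $w=1$.) Localizing \eqref{eq:IR0} in
$k$ and using \eqref{eq:F}, we find almost everywhere
\[
0\le\mathsf g\le\sqrt{\frac{3e}2}\,\frac{w}{\sqrt{1-\kappa}},\qquad w\le\sqrt2,
\qquad\text{and}\quad\int w^2=1 .
\]
The sum rules $\tau(KG)=e$ and $\tau(G)=S(S+1)$ combine to give
\begin{equation}\label{eq:sum}
e+0.32\,S(S+1)=1.32\,m_{\rm LRO}^2+\int y\,\mathsf g,\qquad y:=\kappa+0.32 .
\end{equation}

We claim that, for $\kappa<1$ and $0\le w\le\sqrt2$,
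\begin{equation}\label{eq:pt}
\frac{|y|\,w}{\sqrt{1-\kappa}}\le\frac{w^2}8+\frac52y^2+r(\kappa).
\end{equation}
For $\kappa\le0.2$ this is the inequality of arithmetic and geometric means. For
$\kappa\ge0.2$, put $\xi=\min\{(1-\kappa)^{-1/2},2\}$. Since $yw\le1.32\sqrt2$, it suffices
to show $\xi yw-w^2/8\le5y^2/2$. The left side increases with $w$ on $[0,\sqrt2]$, so we
may take $w=\sqrt2$. By convexity of $(1-\kappa)^{-1/2}$ on $[0.2,0.75]$ we have
$\xi\le1.61y+0.29$. It remains to check that $0.223y^2-0.411y+0.25\ge0$, and this quadratic
has negative discriminant.

By Lemma~\ref{lem:kernel}, the integral of the right side of \eqref{eq:pt} is at most
\[
0.125+2.5\,(0.13+0.1024)+0.071<0.78 .
\]
Hence \eqref{eq:sum} yields
\[
1.32\,m_{\rm LRO}^2\ge0.32\,S(S+1)+e-0.78\sqrt{3e/2}\ge0.32\,S(S+1)-0.2282 .
\]
Since $S(S+1)\ge3/4$, we obtain $m^2_{\rm LRO}\ge S(S+1)/100$.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
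\section{The weak coupling limit}
\label{sec:weak}

For real $g,g'\in\ell^2(\LL)$ we write $c(g)=\sum_xg_xc_x$ and
$s^a(g,g')=\frac12c(g)^\dagger\sigma^ac(g')$. We will use the bound
\begin{equation}\label{eq:Vc}
\|[V,c_\alpha(g)]\|\le C\|g\|_2 .
\end{equation}
It follows from $\|\sum_xg_xS^a_xc_{x\beta}\|\le S\|g\|_2$, which is seen by diagonalizing
all the $S_x^a$ for the given $a$.

\begin{lemma}\label{lem:resp}
Let $0<J\le1$ and $0\le\zeta\le1$, and let $\omega$ be a ground state of $H+\zeta W$.
Let $B$ be a Hermitian polynomial in the localized spins.

{\rm(a)} If $g=\phi(T)\delta_y$ and $g'=\phi'(T)\delta_y$ with real functions
$|\phi|,|\phi'|\le1$, then $|\omega(Bs^a(g,g'))|\le CJ\|B\|$.

{\rm(b)} For fixed $B$ and $y$, uniformly in $\omega$ as $J+\zeta\to0$,
\[
\varepsilon_y\,\omega(Bs_y^a)=-\frac J2\sum_z\chi_{yz}\re\omega(BM_z^a)+o(J).
\]
\end{lemma}

\begin{proof}
Let $Q_\pm$ be the projections onto the positive and negative spectrum of $-T$. The
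operators $a(g)=c(Q_+g)$ and $b(g)=c(Q_-g)^\dagger$ annihilate the Fermi sea, whose energy
per site we call $e_0$. Let $q$ stand for a spin component of either operator. Then
$[H_0,q(g)]=-q(|T|g)$, and
\[
\mathcal K:=\omega(H_0)-e_0=\frac12\sum_{y\in{\rm cell}}\sum_q
\|q(|T|^{1/2}\delta_y)\Omega\|^2 .
\]
By translation invariance, for every bounded function $\psi$,
\begin{equation}\label{eq:q}
\|q(\psi(|T|)|T|^{1/2}\delta_y)\Omega\|\le\sqrt{2\mathcal K}\,\sup|\psi| .
\end{equation}
Split $g$ at the energy $\eta=\mathcal K^{1/3}$. Then \eqref{eq:dos} and \eqref{eq:q} give
$\|q(g)\Omega\|\le C\mathcal K^{1/3}$.

Define
$s^-(t)=\frac12\sum_{\alpha,\beta}b_\alpha(e^{-t|T|}g)\,\sigma^a_{\alpha\beta}\,
a_\beta(e^{-t|T|}g')$.
Since $\sigma^a$ is traceless, $s^a(g,g')$ is the sum of $s^-(0)$, the adjoint of a term of
the same form, and terms of the form $q^\dagger q$. The last kind contributes at most
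$C\|B\|\mathcal K^{2/3}$ to $\omega(Bs^a)$, because $B$ commutes with the fermions.

In each of the two terms of $ds^-/dt$, let the differentiated factor act on $\Omega$.
Estimate it by \eqref{eq:q}, and estimate the other factor in norm by \eqref{eq:dos}.
This gives $\|(ds^-/dt)\Omega\|\le C\sqrt{\mathcal K}(1+t)^{-3/2}$, and so
\begin{equation}\label{eq:sm}
\|s^-(t)\Omega\|\le C\sqrt{\mathcal K}\,(1+t)^{-1/2}.
\end{equation}
As $\mathcal K\le C$, we conclude that $|\omega(Bs^a)|\le C\|B\|\sqrt{\mathcal K}$.
Now compare $\omega$ with the product of the Fermi sea and the restriction of $\omega$ to
the spins. This gives $\mathcal K\le-J\omega(V)\le CJ\sqrt{\mathcal K}$. Thus
$\mathcal K\le CJ^2$, which proves (a).

For (b), take $g=g'=\delta_y$ and $A=\int_0^Rs^-(t)\,dt$. Then $[H_0,A]=s^-(R)-s^-(0)$.
By \eqref{eq:Vc}, $BA$ is in the domain of the commutator with the Hamiltonian, and
stationarity gives
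\[
\omega(Bs^-(0))=\omega(Bs^-(R))+\omega([JV+\zeta W,B]A)+J\omega(B[V,A]).
\]
By \eqref{eq:sm}, the first two terms on the right are $O(JR^{-1/2})$ and
$O(RJ(J+\zeta))$. In the third, write
\[
[V,ba]=[V,b]a-[V,a]b+\{b,[V,a]\}.
\]
The first two summands contribute $O(RJ\mathcal K^{1/3})$. Put
$g_t^\pm=Q_\pm e^{-t|T|}\delta_y$, so that $g_t^-(z)=\varepsilon_y\varepsilon_zg_t^+(z)$.
The contribution of the anticommutator to $[V,A]$ is
\[
-\frac12\int_0^Rdt\sum_zg_t^-(z)g_t^+(z)S_z^a
=-\frac{\varepsilon_y}2\sum_z\int_0^Rg_t^+(z)^2\,dt\;M_z^a .
\]
By the Plancherel theorem, $\chi_{yz}=2\int_0^\infty g^+_t(z)^2dt$. Finally,
$\omega(Bs_y^a)=2\re\omega(Bs^-(0))+O(J^{4/3})$. We divide by $J$, let $J+\zeta\to0$, and
then let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:RKKY}(a)]
Let $e(J,\zeta)$ be the ground state energy per site of $H+\zeta W$, let
$\omega_{J,\zeta}$ be a ground state, and let $w_0$ be the minimal energy per site of $W$.
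Lemma~\ref{lem:resp}(b) with $B=S^a_y$ gives
\begin{equation}\label{eq:VW}
\omega_{J,\zeta}(V)=2J\,\omega_{J,\zeta}(W)+o(J).
\end{equation}
The function $e(\cdot,\zeta)$ is concave and has $\omega_{J,\zeta}(V)$ as a supergradient.
Integrating \eqref{eq:VW} at $\zeta=0$ gives $e(J,0)\ge e_0+J^2w_0-o(J^2)$.

For the reverse inequality take $\zeta=J$. For $0<J'\le J$, Lemma~\ref{lem:resp}(a) and a
product trial state show that $J\omega_{J',J}(W)\le Jw_0+CJ^2$. Integrating \eqref{eq:VW}
over $J'$ now gives $e(J,J)=e_0+Jw_0+J^2w_0+o(J^2)$. With $\omega_{J,J}$ as a trial state we
have $e(J,0)\le e(J,J)-Jw_0$. Hence $e(J,0)=e_0+J^2w_0+o(J^2)$.

For fixed $\vartheta\in(0,1)$, concavity yields
\[
\omega_{J,0}(V)\le\frac{e(J,0)-e(\vartheta J,0)}{(1-\vartheta)J}=(1+\vartheta)Jw_0+o(J).
\]
Using \eqref{eq:VW} and letting $\vartheta\nearrow1$, we get
$\limsup_{J\to0}\omega_{J,0}(W)\le w_0$.
\end{proof}

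%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Long-range order at non-zero coupling}
\label{sec:LRO}

Theorem~\ref{th:RKKY} gives order on any fixed length scale when $J$ is small. We now show
that it persists on all larger scales. In this section the constants $C$ are independent
of $\Delta$.

Let $\omega_\lambda$ be an $\mathrm{SU}(2)$ invariant ground state of $H_\lambda(0)$, where
$p_x$ transforms like $\hat c_x$. For indices $i\ne j$ of the form $(x,\alpha)$,
\eqref{eq:pull} gives
\begin{equation}\label{eq:p}
\|p_i\Omega\|\le\lambda/\Delta,\qquad\|p_ip_j\Omega\|\le\lambda^2/\Delta^2 .
\end{equation}
So we can choose a sequence $\lambda\to0$ along which $\omega_\lambda$ converges to an
$\mathrm{SU}(2)$ invariant ground state $\omega$ of $H$, and along which all the limits
\[
\Gamma_{xy}=\lim_{\lambda\to0}\frac1{2\lambda^2}\sum_\alpha\alpha\,
\omega_\lambda(M_x^3O_{y\alpha})
\]
exist. The kernel $\Gamma$ is real, bounded and translation invariant.

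\subsection{Infrared bound}

\begin{lemma}\label{lem:IR}
For real $g,h$ of finite support,
\[
|\av{g,\Gamma Lh}|\le CJ\,\|g\|_2\,\bigl(\|Lh\|_1^2+\av{h,Lh}\bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Put $\varphi_{x\alpha}=\alpha(Lh)_x/2$. In Lemma~\ref{lem:local} we have
\[
\mathbf H_1=\sum_i\varphi_iO_i,\qquad
\mathbf H_2=-\frac12\sum_i\varphi_i^2O_i+2\lambda^4\av{h,Lh}.
\]
We choose $B=\mathcal N+\lambda^2\mu A$, where $\mathcal N=\sum_i\varphi_ip_i^\dagger p_i$,
$A=M^3[g]$ and $\mu\in\mathbb R$. The mixed double commutators vanish, so
\[
\mathcal C(B)=-\frac12\sum_i\varphi_i^2\,\omega_\lambda(O_i)+\lambda^4\mu^2\,\mathcal C(A).
\]
Since $\{p_i^\dagger p_i,O_i\}=O_i$, we also have
\[
\omega_\lambda(\{\mathcal N,\mathbf H_1\})=\sum_i\varphi_i^2\,\omega_\lambda(O_i)
+2\sum_{i\ne j}\varphi_i\varphi_j\,\omega_\lambda(p_i^\dagger p_iO_j).
\]
The three sums of $\varphi_i^2\,\omega_\lambda(O_i)$ in \eqref{eq:local} cancel. By
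\eqref{eq:p}, $|\omega_\lambda(p_i^\dagger p_iO_j)|\le2\lambda^4$ for $i\ne j$. Dividing
\eqref{eq:local} by $\lambda^4$ and letting $\lambda\to0$, we obtain
\[
\mu^2\,\mathcal C(A)+2\mu\av{g,\Gamma Lh}+C\bigl(\|Lh\|_1^2+\av{h,Lh}\bigr)\ge0 ,
\]
with $\mathcal C(A)$ now evaluated in $\omega$. Only $JV$ fails to commute with $A$. Hence,
by Lemma~\ref{lem:resp}(a),
\[
\mathcal C(A)=-\frac J2\sum_xg_x^2\,\omega(S_x^1s_x^1+S_x^2s_x^2)\le CJ^2\|g\|_2^2 .
\]
Optimizing over $\mu$ proves the lemma.
\end{proof}

The next lemma relates $\Gamma$ to an ordinary correlation function.

\begin{lemma}\label{lem:Gamma}
If $g$ is real with finite support and $\|g\|_1\le1$, then
\[
\Bigl|\av{g,\Gamma\delta_y}+\frac2\Delta\,\varepsilon_y\,\omega(M^3[g]s_y^3)\Bigr|
\le\frac{CJ}{\Delta^2}.
\]
\end{lemma}

\begin{proof}
Let $y\in\mathsf A$, $A=M^3[g]$ and $v=(\Delta+T)^{-1}\delta_y$, so that
$\|v\|_1\le2/\Delta$. We have
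$[H_\lambda(0),p^\dagger_{y\alpha}]=\Delta p^\dagger_{y\alpha}+\lambda c^\dagger_{y\alpha}$
and $[H_0,c(v)]=c(Tv)$. Stationarity applied to $p^\dagger_{y\alpha}Ac_\alpha(v)$ gives
\[
\omega_\lambda(Ap^\dagger_{y\alpha}c_{y\alpha})
+\lambda\,\omega_\lambda(Ac^\dagger_{y\alpha}c_\alpha(v))
=-\omega_\lambda\Bigl(p^\dagger_{y\alpha}\Bigl[JV+\sum_iO_i,\,Ac_\alpha(v)\Bigr]\Bigr).
\]
The commutator has norm at most $C(J+\lambda)/\Delta$. By \eqref{eq:p}, the right side is
at most $C\lambda(J+\lambda)/\Delta^2$ in absolute value. Multiply by $\alpha/\lambda$, sum
over $\alpha$, take the real part and let $\lambda\to0$. We find
\[
\bigl|\av{g,\Gamma\delta_y}+2\re\omega(As^3(\delta_y,v))\bigr|\le CJ/\Delta^2 .
\]
Now $v-\delta_y/\Delta=\phi(T)\delta_y$ with $|\phi|\le C/\Delta^2$ on the spectrum of $T$,
and Lemma~\ref{lem:resp}(a) gives the claim. For $y\in\mathsf B$, use
$p^\dagger_{y\alpha}Ac_\alpha(v)^\dagger$ with $v=(\Delta-T)^{-1}\delta_y$. The sign
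$\varepsilon_y$ then arises from
$\sum_\alpha\alpha\,c_{y\alpha}c_\alpha(v)^\dagger=-2s^3(v,\delta_y)$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

Let $P=1-L/6$ be the transition matrix of the lazy random walk on $\LL$. It satisfies
$P^n_{xy}\le C/n$. Define
\[
X(n)=\frac12\sum_{y\in{\rm cell}}\varepsilon_y\,\omega\bigl(M^3[P^n\delta_y]\,s^3_y\bigr).
\]
Take $g=P^n\delta_y$ and $h=\frac16\sum_{j=n}^{3n-1}P^j\delta_y$. Then
$Lh=(P^n-P^{3n})\delta_y$, and
\[
\|g\|_2^2\le C/n,\qquad\|Lh\|_1\le2,\qquad\av{h,Lh}\le\av{h,P^n\delta_y}\le C .
\]
Lemma~\ref{lem:IR} and the cyclicity of $\tau$ give
\[
|\tau(P^{2n}\Gamma)-\tau(P^{4n}\Gamma)|\le CJn^{-1/2}.
\]
We sum this bound over powers of two and apply Lemma~\ref{lem:Gamma} at both ends. For
powers of two $2\le n\le n'$, this gives
\begin{equation}\label{eq:scales}
|X(n)-X(n')|\le CJ\bigl(\Delta n^{-1/2}+\Delta^{-1}\bigr).
\end{equation}

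As $n\to\infty$, $\hat P(k)^n$ tends to zero for $k\ne0$, and to the projection onto
$(1,1)$ for $k=0$. By the mean ergodic theorem, $X(n)$ therefore converges to
\begin{equation}\label{eq:erg}
X(\infty)=\int m(\omega')\,m_{\rm c}(\omega')\,\nu(d\omega'),
\end{equation}
where $\nu$ is the ergodic decomposition of $\omega$.

Now fix $\Delta$ and take any sequence $J\to0$. Along a subsequence, the states $\omega$
restricted to the spins converge to a state $\omega_*$, with correlation kernel $G$.
For fixed $n$, Lemma~\ref{lem:resp}(b) and rotation invariance give
$X(n)/J\to-\frac16\tau(P^nG\chi)$. By dominated convergence and Theorem~\ref{th:RKKY},
\[
\lim_{n\to\infty}\tau(P^nG\chi)=\chi_*\,m_{\rm LRO}^2(\omega_*)\ge\chi_*S(S+1)/100 .
\]
In \eqref{eq:scales} let $n'\to\infty$, then $J\to0$, and then $n\to\infty$. Since the
sequence was arbitrary, we obtain
\[
\limsup_{J\to0}\frac{X(\infty)}J\le-\frac{\chi_*S(S+1)}{600}+\frac C\Delta .
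\]
We choose $\Delta$ so large that the right side is negative. There is then $c>0$ such that
$X(\infty)\le-cJ$ for all small $J$.

By \eqref{eq:erg}, some ground state $\omega'$ satisfies
$m(\omega')m_{\rm c}(\omega')\le-cJ$. After a spin rotation we may assume $m(\omega')>0$.
We have $m(\omega')\le S$, and $|m_{\rm c}(\omega')|\le CJ$ by Lemma~\ref{lem:resp}(a).
Hence $m(\omega')\ge c/C$ and $cJ/S\le-m_{\rm c}(\omega')\le CJ$. The averaging in
Sec.~\ref{sec:PH} makes the density equal to one.

Finally, for $b>0$ the variational principle gives
\[
\omega'(H)-b\,m(\omega_b)\le\omega_b(H)-b\,m(\omega_b)\le\omega'(H)-b\,m(\omega').
\]
Thus $m(\omega_b)\ge m(\omega')$.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Properties of the RKKY kernel}
\label{app}

Here we prove Lemma~\ref{lem:kernel}.

\subsection{Reflection positivity}

Let $T_{\rm L}$ be the adjacency matrix of a half-plane. Let $\Pi$ be the projection onto
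its boundary sites, which all lie in one sublattice. For $u\ne0$ put
$R=(T_{\rm L}-iu)^{-1}$ and $Y=\Pi R\Pi=iu\,\Pi(T_{\rm L}^2+u^2)^{-1}\Pi$. On even and odd
functions, $T$ acts as $T_{\rm L}+\Pi$ and $T_{\rm L}-\Pi$. Hence
\[
(T-iu)^{-1}_{x,\theta y}=\tfrac12\bigl[(R^{-1}+\Pi)^{-1}-(R^{-1}-\Pi)^{-1}\bigr]_{xy}
=-\bigl[R\,\Pi(1-Y^2)^{-1}\Pi R\bigr]_{xy}.
\]
The matrix $1-Y^2$ is real and positive. The matrix $R$ is symmetric, and each row of
$R\Pi$ is either real or purely imaginary. So the last expression is $-\eta_x\eta_yk(x,y)$,
with $\eta_x\in\{1,i\}$ and a real positive semidefinite kernel $k$. Its squared modulus
$k(x,y)^2$ is positive semidefinite by the Schur product theorem. Integrating over $u$
proves (a).

\subsection{The second moment}

Let $\theta_0,\theta_1,\theta_2$ be independent uniform angles, and put $e_j=e^{i\theta_j}$,
$z=e_0+e_1+e_2$ and $E=|z|$. The law of $E$ is the spectral measure of $|T|$ at a site.
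We write $\av{\cdot}$ for the expectation and $w_s=\av{E^s}$. Then $w_2=3$, and
by~\cite{BNSW},
\[
w_{-1}=\frac{3\cdot2^{1/3}}{16\pi^4}\,\Gamma(\tfrac13)^6=0.89644\ldots,\qquad
w_1=w_{-1}+\frac{27\cdot2^{2/3}}{4\pi^4}\,\Gamma(\tfrac23)^6=1.57459\ldots.
\]

Let $\tilde E$ be an independent copy of $E$. Carrying out the integral in \eqref{eq:W},
we find that each sublattice contributes $w_{-1}/4=0.22411\ldots$ to $\chi_*$. The on-site
value and the total $\beta_1$ over the three neighbors are
\[
\chi_{xx}=\frac12\Bigl\langle\frac1{E+\tilde E}\Bigr\rangle,\qquad
\beta_1=\frac16\Bigl\langle\frac{E\tilde E}{E+\tilde E}\Bigr\rangle .
\]
The Cauchy--Schwarz inequality and the bound $E\tilde E\le(E+\tilde E)^2/4$ give
\[
0.1084\le\frac{w_1^3}{36}\le\beta_1\le\frac{w_1}{12}\le0.1313 .
\]
Let $\beta_2=w_{-1}/4-\chi_{xx}$ be the total over the other sites of the same sublattice.
Jensen's inequality gives $\beta_2\le w_{-1}/4-1/(4w_1)\le0.0654$. The Cauchy--Schwarz
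inequality gives
\[
\beta_2=\frac18\Bigl\langle\frac{(E-\tilde E)^2}{E\tilde E(E+\tilde E)}\Bigr\rangle
\ge\frac18\,\frac{(2w_1w_{-1}-2)^2}{6w_{-1}-2w_1}\ge0.0379 .
\]
In particular $Z=w_{-1}/4+\beta_2\le0.29$.

By symmetry, the values $\chi_{xy}$, $y\ne x$, occur in equal triples on the opposite
sublattice and in equal sextuples on the same sublattice. Therefore
\[
\int\kappa^2=\sum_yK_{xy}^2
\le\frac{\frac13\bigl[\beta_1^2+(w_{-1}/4-\beta_1)^2\bigr]+\frac16\beta_2^2}{Z^2}
\le\frac{0.00862+\beta_2^2/6}{(0.2241+\beta_2)^2}.
\]
The last expression decreases on the allowed range of $\beta_2$, and it is less than $0.13$
at $\beta_2=0.0379$. Also $\int\kappa=K_{xx}=0$. This proves (b).

\subsection{The upper band}

The two diagonal entries of $\hat K(k)$ are equal and at most $\beta_2/Z$. Thus
$\kappa_-\le\beta_2/Z<3/4$, and $r(\kappa_-)=0$. For the same reason, the eigenfunction for
$\kappa_+$ can be chosen as a Bloch wave $f$ with $|f_x|=1$. Let
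$\phi_0,\phi_1,\phi_2$ be its phase differences along the three bonds, and put
\[
\gamma=\tfrac13\Bigl|\sum_je^{i\phi_j}\Bigr|,\qquad
\rho^2=\tfrac92(1-\gamma^2)=\sum_{i<j}\bigl(1-\cos(\phi_i-\phi_j)\bigr).
\]
These two numbers depend only on $k$. We will show that
\begin{equation}\label{eq:Dbound}
\mathcal D:=Z(1-\kappa_+)\ge0.075\min\{\rho,1\}.
\end{equation}

The number $\mathcal D$ is the value per site of $\frac12\sum_{x,y}\chi_{xy}|f_x-f_y|^2$.
By \eqref{eq:W}, it is $\int du/4\pi$ of the squared Hilbert--Schmidt norm per site of
$(T-iu)^{-1}-(\bar fTf-iu)^{-1}$. Put $z'=\sum_je^{i\phi_j}e_j$ and $E'=|z'|$.
The resolvent identity in momentum space gives
\begin{align}
\mathcal D&=\int\frac{du}{4\pi}\Bigl\langle\frac{|z-z'|^2}{(u^2+E^2)(u^2+E'^2)}\Bigr\rangle
=\Bigl\langle\frac{|z-z'|^2}{4EE'(E+E')}\Bigr\rangle\notag\\
&=\frac12\Bigl\langle\frac{|z-z'|^2}{E(E+E')^2}\Bigr\rangle .\label{eq:D}
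\end{align}
The last step uses the symmetry between $z$ and $z'$.

Let $\varpi=e^{2\pi i/3}$ and $z_\pm=\sum_j\varpi^{\pm j}e_j$, and expand
$e^{i\phi_j}=u_0+u_+\varpi^j+u_-\varpi^{-j}$. Then
\[
z'=u_0z+u_+z_++u_-z_-,\qquad|z_+|^2+|z_-|^2=9-E^2,
\]
while $|u_0|=\gamma$ and $|u_+|^2+|u_-|^2=1-\gamma^2$. The condition $|e^{i\phi_j}|=1$
implies $u_+\bar u_0+u_0\bar u_-+u_-\bar u_+=0$. Hence
$\gamma\bigl||u_+|-|u_-|\bigr|\le|u_+u_-|$. Squaring and solving for $|u_+u_-|$ gives
$|u_+u_-|\ge\gamma(1-\gamma)$, that is,
\[
(|u_+|+|u_-|)^2\ge(1-\gamma)(1+3\gamma).
\]

We average over the six permutations of the $\theta_j$. They fix $z$ and
$\ell:=\max|z_\pm|$. Cyclic permutations multiply $z_+$ and $z_-$ by conjugate cube roots
of unity, and one transposition exchanges them. Consequently the average of $|z-z'|$ is at
least $\ell(|u_+|+|u_-|)/2$. The average of $E'^2$ is
$\gamma^2E^2+(1-\gamma^2)(9-E^2)/2\le E^2+\rho^2$. Applying the Cauchy--Schwarz inequality
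to this average in \eqref{eq:D}, we obtain
\begin{equation}\label{eq:D2}
\mathcal D\ge\frac{(1-\gamma)(1+3\gamma)}8
\Bigl\langle\frac{\ell^2}{E\,(E+\sqrt{E^2+\rho^2})^2}\Bigr\rangle .
\end{equation}

The joint law of $E$ and $\ell$ is unchanged if we take $\theta_0=-\theta_1-\theta_2$.
The map $(\theta_1,\theta_2)\mapsto z$ then has a Jacobian of absolute value
$\bigl||z_+|^2-|z_-|^2\bigr|/(2\sqrt3)\le\ell^2/(2\sqrt3)$. Every $z$ with $|z|<1$ has six
preimages. Indeed, the $e_j$ are the solutions $\xi$ of $\xi^2(\xi-z)/(1-\bar z\xi)=1$, and
a Blaschke product of degree three takes the value $1$ at three distinct points of the unit
circle. So for every $\Phi\ge0$,
\[
\av{\ell^2\Phi(E)}\ge\frac{6\cdot2\sqrt3}{4\pi^2}\int_{|z|<1}\Phi(|z|)\,d^2z
=\frac{6\sqrt3}\pi\int_0^1\Phi(E)\,E\,dE .
\]
Inserting this into \eqref{eq:D2} gives
\[
\mathcal D\ge\frac{\sqrt3}{6\pi}\,\frac{1+3\gamma}{1+\gamma}\,I(\rho),\qquad
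I(\rho)=\int_0^1\frac{\rho^2\,dE}{(E+\sqrt{E^2+\rho^2})^2}=\frac\rho6\,(4-3t-t^3),
\]
where $t=(\sqrt{1+\rho^2}-1)/\rho$. The function $I$ is increasing and $I(\rho)/\rho$ is
decreasing. Also $I(1)>0.4477$, $I(3/2)>0.5602$ and $\sqrt3/(6\pi)>0.09188$.
There are three cases.
\begin{itemize}
\item If $\gamma\ge1/\sqrt2$, then
$\mathcal D\ge0.09188\cdot1.828\cdot0.4477\min\{\rho,1\}$.
\item If $0.3\le\gamma\le1/\sqrt2$, then $\rho\ge3/2$ and
$\mathcal D\ge0.09188\cdot1.461\cdot0.5602$.
\item If $\gamma\le0.3$, the nearest neighbors alone give
$\mathcal D\ge\beta_1(1-\gamma)\ge0.1084\cdot0.7$.
\end{itemize}
Each constant exceeds $0.075$, which proves \eqref{eq:Dbound}.

Since $Z\le0.29$, we have $1-\kappa_+\ge\frac14\min\{\rho,1\}$, and so
$r(\kappa_+)\le2.64\sqrt2\,(\rho^{-1/2}-1)_+$. As $k$ varies, $x_1=\phi_0-\phi_1$ and
$x_2=\phi_1-\phi_2$ are independent and uniform on $[-\pi,\pi]$. If $\rho\le s\le1$, then
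$|x_1|$, $|x_2|$ and $|x_1+x_2|$ are at most $\pi/2$. On that range $1-\cos x\ge4x^2/\pi^2$,
so
\[
x_1^2+x_2^2+(x_1+x_2)^2\le\pi^2s^2/4 .
\]
This ellipse occupies the fraction $\pi s^2/(16\sqrt3)$ of the Brillouin zone. Therefore
\[
\int r(\kappa)\le\frac12\cdot2.64\sqrt2\cdot\frac\pi{16\sqrt3}\int_0^1(s^{-1/2}-1)\,2s\,ds
=\frac{1.32\sqrt2\,\pi}{48\sqrt3}<0.071 .
\]
This proves (c).\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}

\bibitem{AKLT} I. Affleck, T. Kennedy, E. H. Lieb and H. Tasaki,
Valence bond ground states in isotropic quantum antiferromagnets,
{\it Commun. Math. Phys.} {\bf 115}, 477--528 (1988).

\bibitem{Assaad} F. F. Assaad,
Quantum Monte Carlo simulations of the half-filled two-dimensional Kondo lattice model,
{\it Phys. Rev. Lett.} {\bf 83}, 796 (1999).

\bibitem{BNSW} J. M. Borwein, D. Nuyens, A. Straub and J. Wan,
Some arithmetic properties of short random walk integrals,
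{\it Ramanujan J.} {\bf 26}, 109--132 (2011).

\bibitem{BR} O. Bratteli and D. W. Robinson,
Operator Algebras and Quantum Statistical Mechanics 1, 2, 2nd ed., Springer (1987, 1997).

\bibitem{Chadha} N. Chadha, T. Wang, P. A. Nosov, M. G. Scheer and E. Khalaf,
Establishing N\'eel order in the square-lattice antiferromagnetic Heisenberg model:
a bootstrap proof, arXiv:2611.03241.

\bibitem{DFF} N. Datta, R. Fern\'andez and J. Fr\"ohlich,
Low-temperature phase diagrams of quantum lattice systems. I,
{\it J. Stat. Phys.} {\bf 84}, 455--534 (1996).

\bibitem{Doniach} S. Doniach,
The Kondo lattice and weak antiferromagnetism,
{\it Physica B+C} {\bf 91}, 231--234 (1977).

\bibitem{DLS} F. J. Dyson, E. H. Lieb and B. Simon,
Phase transitions in quantum spin systems with isotropic and nonisotropic interactions,
{\it J. Stat. Phys.} {\bf 18}, 335--383 (1978).

\bibitem{FL} R. L. Frank and E. H. Lieb,
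Possible lattice distortions in the Hubbard model for graphene,
{\it Phys. Rev. Lett.} {\bf 107}, 066801 (2011).

\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon,
Phase transitions and reflection positivity. I,
{\it Commun. Math. Phys.} {\bf 62}, 1--34 (1978).

\bibitem{GK} Y. Goto and T. Koma,
Nambu--Goldstone modes in a lattice Nambu--Jona-Lasinio model with multi flavor
symmetries, arXiv preprint (2023).

\bibitem{GK2} Y. Goto and T. Koma,
Antiferromagnetic long-range order in a lattice fermion model, arXiv:2508.12421.

\bibitem{KL} T. Kennedy and E. H. Lieb,
An itinerant electron model with crystalline or magnetic long range order,
{\it Physica A} {\bf 138}, 320--358 (1986).

\bibitem{KLS} T. Kennedy, E. H. Lieb and B. S. Shastry,
Existence of N\'eel order in some spin-1/2 Heisenberg antiferromagnets,
{\it J. Stat. Phys.} {\bf 53}, 1019--1030 (1988).

\bibitem{Koma} T. Koma,
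Nambu--Goldstone modes for superconducting lattice fermions, arXiv:2201.13135.

\bibitem{KT} T. Koma and H. Tasaki,
Symmetry breaking in Heisenberg antiferromagnets,
{\it Commun. Math. Phys.} {\bf 158}, 191--214 (1993).

\bibitem{Lieb} E. H. Lieb,
Flux phase of the half-filled band,
{\it Phys. Rev. Lett.} {\bf 73}, 2158 (1994).

\bibitem{MN} N. Macris and B. Nachtergaele,
On the flux phase conjecture at half-filling: an improved proof,
{\it J. Stat. Phys.} {\bf 85}, 745--761 (1996).

\bibitem{Marshall} W. Marshall,
Antiferromagnetism, {\it Proc. R. Soc. A} {\bf 232}, 48--68 (1955).

\bibitem{RDA} M. Raczkowski, B. Danu and F. F. Assaad,
Breakdown of heavy quasiparticles in a honeycomb Kondo lattice: a quantum Monte Carlo
study, {\it Phys. Rev. B} {\bf 106}, L161115 (2022).

\bibitem{RK} M. A. Ruderman and C. Kittel,
Indirect exchange coupling of nuclear magnetic moments by conduction electrons,
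{\it Phys. Rev.} {\bf 96}, 99 (1954).

\bibitem{Saremi} S. Saremi,
RKKY in half-filled bipartite lattices: graphene as an example,
{\it Phys. Rev. B} {\bf 76}, 184430 (2007).

\bibitem{Shen} S.-Q. Shen,
Total spin and antiferromagnetic correlation in the Kondo model,
{\it Phys. Rev. B} {\bf 53}, 14252 (1996).

\bibitem{Tsunetsugu} H. Tsunetsugu,
Rigorous results for half-filled Kondo lattices,
{\it Phys. Rev. B} {\bf 55}, 3042 (1997).

\bibitem{TSU} H. Tsunetsugu, M. Sigrist and K. Ueda,
The ground-state phase diagram of the one-dimensional Kondo lattice model,
{\it Rev. Mod. Phys.} {\bf 69}, 809 (1997).

\bibitem{YS} T. Yanagisawa and Y. Shimoi,
Ground state of the Kondo--Hubbard model at half filling,
{\it Phys. Rev. Lett.} {\bf 74}, 4939 (1995).

\end{thebibliography}
\end{document}
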